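\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
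\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Jacquet sheaves and branching]{Jacquet sheaves and the discrete part of unitary branching laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be an irreducible unitary representation of a semisimple Lie group $G$, and let $H$ be a reductive subgroup. We determine the discrete part of the restriction of $\pi$ to $H$, with multiplicities, from the Harish-Chandra module of $\pi$. No admissibility, temperedness or regularity is assumed. The answer is read off from an explicit quotient of the localization of this module on the flag variety of $H$. We deduce an algebraic test for the continuity of symmetry breaking operators, and a restriction theorem for cohomological representations which includes the case of trivial coefficients.
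\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\pi$ be an irreducible unitary representation of a semisimple Lie group $G$, and $H\subset G$ a reductive subgroup. Write $K$ and $L=H\cap K$ for maximal compact subgroups, and $V$ for the space of $K$-finite vectors of $\pi$. The first half of the branching problem asks which irreducible representations $\sigma$ of $H$ occur as closed subspaces of $\res_H(\pi)$, and how often. When $\pi$ is a Discrete Series, $H$ is symmetric and the restriction is admissible, Gross and Wallach \cite{GW} and {\O}rsted and Vargas \cite{OV} answer by duality formulas. In their situation $V$ is already a direct sum of irreducible $(\fh,L)$-modules, so the problem is algebraic from the start.

If $V$ is not such a sum, it has no irreducible $(\fh,L)$-submodule at all \cite{Ko1}. The discrete components are then visible only as quotients of $V$. But $V$ usually has continuous families of irreducible quotients that do not occur, and one must decide which quotients are continuous for the Hilbert norm. As Kobayashi points out in \cite{Ko2}, no general procedure for finding branching laws has been available.

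The purpose of this paper is to determine the discrete part for every $\pi$ and every $H$. We localize $V$ on the flag variety $X$ of $\fh$, and divide by the contribution of the elements of $U(\fg)$ of very negative weight. The quotient splits into generalized eigensheaves $\cJ_\Lambda$, which we call \emph{Jacquet sheaves}. The inner product plays no part in their definition. If $\sigma$ is unitary with regular infinitesimal character $\Lambda$, and $\Re\Lambda$ is dominant, we show that
\begin{equation*}
\dim\Hom_H(\sigma,\res_H(\pi))=\dim\Hom_{\fh,L}\bigl(\sigma,\Gamma(X,\cJ_\Lambda)\bigr)\tag{$\ddag$}
\end{equation*}
in $\{0,1,\dots,\infty\}$. For singular $\Lambda$, the same holds with an explicit submodule of $\Gamma(X,\cJ_\Lambda)$. Theorem~\ref{thm:main} gives more than the dimensions: it describes algebraically the kernel, on $V$, of the orthogonal projector onto the $\Lambda$-eigenspace.

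One consequence is Corollary~\ref{cor:sbo}. For regular $\Lambda$, an algebraic symmetry breaking operator factors through this projector exactly when a certain set of weights is bounded on one side. The condition is often immediate. For instance, it shows that $A_{\mathfrak q\cap\fh}(\lambda)$ is a discrete component of $A_{\mathfrak q}(\lambda)$ whenever $\fh$ contains the noncompact part of the nilradical of $\mathfrak q$ (Theorem~\ref{thm:coh}). For split $H$, it expresses multiplicities of Langlands quotients through Casselman's Jacquet module of $V$ (Proposition~\ref{prop:split}).

The proof passes to the complex group, following Flensted-Jensen. There the Laplace transform of the spectral measure of a vector becomes a spherical mean of a matrix coefficient. The discrete components appear as residues in the asymptotic expansion of this mean. The main point is that no residue allowed by the algebra can vanish for analytic reasons. This comes from Kashiwara's Hermitian duality, and from the injectivity of the Poisson transform on the flag varieties of both $\fg$ and $\fh$.

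We do not treat the continuous spectrum. Also, in this generality the answer is a sheaf given by generators and relations, and not a closed numerical formula.

The paper is organized as follows. Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:main} we state the main theorem, derive the criterion for symmetry breaking operators, and comment on earlier work. Sections~\ref{sec:asym} and~\ref{sec:proof} contain the proof. Section~\ref{sec:ex} presents examples.

\section{Preliminaries and some notation}\label{sec:prelim}

Let $G$ be a connected linear semisimple Lie group, with complexification $G_\C$ and Cartan involution $\theta$, and let $K=G^\theta$. Let $H_\C\subset G_\C$ be a connected reductive algebraic subgroup, defined over $\R$ and $\theta$-stable, and let $H$ be the identity component of its real points. German letters denote complex Lie algebras, and $\fg=\mathfrak k+\mathfrak p$ is the Cartan decomposition. The compact real forms attached to $\theta$ are $G_c\supset H_c$. We write $D\mapsto D^\dagger$ for the conjugate linear anti-automorphism of $U(\fg)$ which is $-1$ on $\mathrm{Lie}(G_c)$.

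Fix a maximal torus $T\subset H_\C$ such that $T_c=T\cap H_c$ is a maximal torus of $H_c$. Let $\ft_\R$ be the real span of its cocharacters. We identify $\ft_\R$ with its dual by the Killing form of $\fg$. Real parts and conjugates in $\ft^*$ refer to $\ft_\R$. Choose positive roots for $\fh$, with corresponding $\fn^\pm$, $N=\exp\fn^+$, $B=T\exp\fn^-$, half sum $\rho$ and Weyl group $W$. The center $Z(\fh)$ of $U(\fh)$ is identified with $S(\ft)^W$. We put
\[
\varpi=\prod_{\alpha>0}\alpha^\vee\in S(\ft).
\]
The involution $\theta$ acts on $Z(\fh)$ through an isometry $\iota_0$ of $\ft_\R$, which preserves the cocharacter lattice and normalizes $W$. Call $\Lambda\in\ft^*$ \emph{Hermitian} if $\bar\Lambda\in W\iota_0\Lambda$. The infinitesimal character of an irreducible unitary representation of $H$ is Hermitian.

From now on $\pi$ is an irreducible unitary representation of $G$, and $V$ is its Harish-Chandra module. Let $V'$ be the same space with the action twisted by $\theta$. The inner product is a pairing between $V$ and $V'$, and $\langle Du,v\rangle=\langle u,D^\dagger v\rangle$.

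Decompose $\res_H(\pi)$ as a direct integral. Sorting the constituents by infinitesimal character gives a projection valued measure $E$ on $\ft^*/W$. Put $P_\Lambda=E(\{\Lambda\})$. The range of $P_\Lambda$ is the Hilbert sum of the discrete components with infinitesimal character $\Lambda$. These fall into finitely many equivalence classes. Hence $P_\Lambda V$ is a semisimple $(\fh,L)$-module, and \emph{its multiplicities are those of the discrete components}. For $u,v\in V$ define a measure on $\ft^*$ by
\[
\int f\,d\mu_{u,v}=\int\sum_{w\in W}f(w\Lambda)\,d\langle E(\Lambda)u,v\rangle,\qquad \mu_u=\mu_{u,u}.
\]
Thus $\mu_{zu}=|z|^2\mu_u$ for $z\in Z(\fh)$, and $\mu_{u,v}(\{\Lambda\})$ is a positive multiple of $\langle P_\Lambda u,v\rangle$.

The support of $\mu_u$ consists of Hermitian points. Their real parts are bounded. Indeed, $u$ is $L$-finite, and by the Langlands classification the unitary representations containing a given $L$-type have infinitesimal characters of bounded real part \cite[Chapters VIII, XIV, XVI]{Kn}. Since $u$ is an analytic vector, the moments of the Casimir operator then give $\int e^{\epsilon|\Lambda|}d\mu_u<\infty$ for some $\epsilon>0$.

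\section{Main Theorem, statement}\label{sec:main}

\subsection{The Jacquet sheaf}
Let $X=B\backslash H_\C$. Let $\fn\subset\cO_X\otimes\fh$ be the bundle with fibre $\Ad(h^{-1})\fn^-$ at $Bh$. For an $\fh$-module $M$, let $\fh$ act diagonally on $\cO_X\otimes M$, and put
\[
\Delta(M)=(\cO_X\otimes M)/\fn(\cO_X\otimes M).
\]
On any $\fh$-stable $\cO_X$-subquotient of $\cO_X\otimes M$ which is killed by $\fn$, the stabilizers act $\cO_X$-linearly through $\ft$. \emph{We always add $\rho$ to this action of $\ft$.} Then the action of $Z(\fh)$ is the restriction of that of $S(\ft)$. Let $\Delta_\Lambda(M)$ be the largest quotient of $\Delta(M)$ on which $\ft$ acts by $\Lambda$. If $\Lambda$ is regular and $\Re\Lambda$ is dominant, $\Delta_\Lambda$ and $\Gamma(X,\cdot)$ are inverse equivalences between modules of infinitesimal character $\Lambda$ and twisted $\mathcal D$-modules \cite{BB}.

Let $\eta$ be a regular dominant cocharacter of $T$. Write $\fg_j$ and $U(\fg)_j$ for the eigenspaces of $\operatorname{ad}\eta$. Let $\cU_k\subset\cO_X\otimes U(\fg)$ be the homogeneous bundle with fibre $\Ad(h^{-1})U(\fg)_{\le k}$ at $Bh$. Fix $0\ne u_0\in V$, and set
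\[
\cV_k=\cU_k\cdot U(\fh)u_0\subset\cO_X\otimes V,\qquad
Q_k=\Delta(V)\big/\text{image of }\cV_{-k}.
\]
The $\cV_k$ are $\fh$-stable, they exhaust $\cO_X\otimes V$, and $\fn\cV_k\subset\cV_{k-1}$. We say that $\eta$ is \emph{generic} if $S(\ft)$ acts locally finitely on every $\cV_k/\cV_{k-1}$, and the same holds for $V'$. In that case $Q_k$ is the direct sum of its generalized eigensheaves $(Q_k)_\Lambda$.

\begin{thm}\label{thm:main}
Let $\pi$ be an irreducible unitary representation of $G$.

i) Every nonempty open cone in the dominant chamber contains a generic $\eta$. For such $\eta$, the sheaf $\cJ_\Lambda=(Q_k)_\Lambda$ is independent of $u_0$ and of $k\gg0$. Let $j_\Lambda:V\to\Gamma(X,\cJ_\Lambda)$ be the natural map.

ii) Let $\eta$ be generic, $\Lambda$ Hermitian and $\Re\Lambda$ dominant. Then, for $u\in V$,
\[
P_\Lambda u=0\quad\Longleftrightarrow\quad\varpi\cdot j_\Lambda(u)=0 .
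\]
Hence $\varpi\cdot j_\Lambda(V)\cong P_\Lambda V$. The multiplicity in $\res_H(\pi)$ of any irreducible unitary $\sigma$ with infinitesimal character $\Lambda$ equals its multiplicity in $\varpi\cdot j_\Lambda(V)$.

iii) If moreover $\Lambda$ is regular, then $\cJ_\Lambda\cong\Delta_\Lambda(P_\Lambda V)$. Thus $\Gamma(X,\cJ_\Lambda)\cong P_\Lambda V$, and $(\ddag)$ holds.
\end{thm}

\begin{rmk}
Every discrete component is covered by ii), since each $W$-orbit contains a point with dominant real part. For regular $\Lambda$ the operator $\varpi$ is invertible on $\cJ_\Lambda$. For singular $\Lambda$ it is nilpotent, and its role is to remove the contribution of the thresholds of the continuous spectrum.
\end{rmk}

\subsection{Symmetry breaking operators}
Let $\sigma$ be an irreducible $(\fh,L)$-module, not assumed unitary. Suppose that its infinitesimal character $\Lambda$ is regular and Hermitian, with $\Re\Lambda$ dominant. A map $\ell\in\Hom_{\fh,L}(V,\sigma)$ induces $\tilde\ell:\cO_X\otimes V\to\Delta_\Lambda(\sigma)$.

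\begin{cor}\label{cor:sbo}
The following are equivalent.

a) $\ell$ factors through $P_\Lambda:V\to P_\Lambda V$.

b) For some generic $\eta$ and some $k$, we have $\tilde\ell(\cU_{-k}u_0)=0$.

c) For every generic $\eta$ there is such a $k$.

\noindent If they hold and $\ell\neq0$, then $\sigma$ is unitary and occurs discretely in $\res_H(\pi)$.
\end{cor}

\begin{proof}
Assume b). The kernel of $\tilde\ell$ is $\fh$-stable, so it contains $\cV_{-k}$. Hence $\tilde\ell$ factors through $\cJ_\Lambda$. Taking global sections and using iii) gives a). If a) holds, iii) shows that $\tilde\ell$ factors through $\cJ_\Lambda$, which gives c). Finally c) implies b) by i).
\end{proof}

\begin{rmk}\label{rmk:jets}
Let $\fu^-\subset\cO_X\otimes\fg$ have fibre $\Ad(h^{-1})\fg_{<0}$ at $Bh$. By the Poincar\'e--Birkhoff--Witt theorem, b) holds as soon as $\tilde\ell$ kills $(\fu^-)^r(\cO_X\otimes V)$ for some $r$.
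\end{rmk}

\subsection{Previous work}
The discretely decomposable case is governed by Kobayashi's theory \cite{Ko1}; see \cite{Kit} for recent criteria. Multiplicities for admissible restrictions of Discrete Series are computed in \cite{GW,OV,Pa}. Oshima \cite{Os} uses $\mathcal D$-modules to bound them for $A_{\mathfrak q}(\lambda)$. Outside the admissible case, He \cite{He} determines the discrete components for the Discrete Series of $U(p,q)$ restricted to $U(p-1,q)$. Non-tempered discrete components were obtained, by estimates for explicit operators, in \cite{SpV,Zh,MO}. These last works concern groups of real rank one.

The tools used below are due to others. The passage to the complex group is from \cite{FJ}. The description of invariant forms by distributions on the flag variety is from \cite{SV}, and rests on \cite{Ka}. The identification of Jacquet modules with nearby cycles is the idea of \cite{ENV}. The sheaf $\cJ_\Lambda$ is a version of that construction in which the Borel subalgebra of $\fh$ varies.

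\section{Main Theorem, asymptotics on the complex group}\label{sec:asym}

\subsection{Two known results}
The first is Helgason's theorem \cite{Hel}. Consider the spherical principal series of a complex reductive group, for a parameter with dominant real part. We normalize it so that finite dimensional spherical representations occur as submodules. Then \emph{the Poisson transform is injective on its distribution vectors}. A Poisson transform is real analytic and invariant under the compact form. So it vanishes if all its antiholomorphic derivatives vanish at the identity.

The second concerns nearby cycles. A pairing of regular holonomic modules, with values in distributions, is \emph{perfect} if it identifies each module with the Hermitian dual of the other in the sense of \cite{Ka}. Part a) below is due to Kashiwara and Malgrange. For b) and c) see \cite{BM} and \cite[\S\S2--3]{Sa}.

\begin{thm}\label{thm:nearby}
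Let $Z$ be a smooth complex variety. Let $\cN,\cN'$ be regular holonomic modules on $Z\times\C^*$, with a perfect pairing $S$. Regard them as modules on $Z\times\C$ by direct image, and let $t$ be the coordinate on $\C$.

a) $\cN$ has a unique exhaustive decreasing filtration $(\cN^\alpha)_{\alpha\in\R}$ with the following properties. Its jumps lie in finitely many cosets of $\mathbb Z$. Each $\cN^\alpha$ is coherent over the ring generated by $\mathcal D_Z$, $t$ and $t\partial_t$, and $t\cN^\alpha=\cN^{\alpha+1}$. On $\gr^\alpha\cN$, the operator $t\partial_t$ has a minimal polynomial whose roots have real part $\alpha$.

b) For sections $a,b$ and a test form $\phi$ on $Z\times\C$, the Mellin transform $\langle S(a,b),\phi\,|t|^{2w}\rangle$, taken with Haar measure on $\C^*$, continues meromorphically in $w$. Every pole is the negative of one of the roots in a). If $a\in\cN^\alpha$, there is no pole with $\Re w>-\alpha$.

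c) Let $a\in\cN^\alpha$ and $b\in\cN'^{\alpha}$. The sum of the residues on $\Re w=-\alpha$ depends only on $\phi|_{t=0}$ and on the classes of $a,b$. It defines a perfect pairing between $\gr^\alpha\cN$ and $\gr^\alpha\cN'$ on $Z$.
\end{thm}

The statement is local on $Z$, so it applies to twisted modules as well.

\subsection{Matrix coefficients}\label{sub:coef}
Assume first that the infinitesimal character $\lambda$ of $V$ is regular, and take $\Re\lambda$ dominant. Then $V=\Gamma(\mathcal Y,\cM)$, where $\mathcal Y$ is the flag variety of $\fg$ and $\cM$ is a simple regular holonomic $\mathcal D_\lambda$-module. Let $\cM'$ be its Hermitian dual, and $S$ their perfect pairing. For global sections $u,v$, the distribution $S(u,v)$ is a distribution vector in a spherical principal series of $G_\C$. The holomorphic and antiholomorphic copies of $\fg$ act on it through $u$ and $v$ respectively. We view it as a functional on the smooth dual principal series $\cE$. Let $m\in\cE$ be a nonzero $G_c$-fixed vector, and put
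\[
\Psi_{u,v}(g)=S(u,v)(g^{-1}m),\qquad g\in G_\C .
\]
This Poisson transform is real analytic and left $G_c$-invariant. Its right holomorphic and antiholomorphic derivatives are obtained by acting on $u$ and $v$. By Helgason's theorem, the invariant pairing $\Psi_{u,v}(1)$ is not zero. Both modules are irreducible, so we may identify $\Gamma(\mathcal Y,\cM')$ with $V'$ in such a way that $\Psi_{u,v}(1)=\langle u,v\rangle$.

In general, the translation principle makes $V$ the summand of $V_1\otimes E_1$ cut out by an infinitesimal character. Here $V_1$ is irreducible with regular infinitesimal character, and $E_1$ is finite dimensional. The construction above does not use unitarity, so it applies to $V_1$. We tensor $S$ with $E_1\otimes\bar E_1$, tensor $\cE$ with the dual space, and tensor $m$ with a $G_c$-invariant inner product on $E_1$. This gives $\cE,m,S,\Psi$ for $V$, with the same formal properties.

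For $Y\in\ft_\R$ set
\[
M_{u,v}(Y)=\int_{H_c}\Psi_{u,v}(e^Yk)\,dk,\qquad
d(Y)=\sum_{w\in W}\epsilon(w)e^{2w\rho(Y)}.
\]
For $q\in S(\ft)$, let $\partial_q$ be the constant coefficient operator with $\partial_qe^{2\Lambda(Y)}=q(\Lambda)e^{2\Lambda(Y)}$. Define $\Phi_{u,v}=\varpi(\rho)^{-1}\partial_\varpi(d\cdot M_{u,v})$.

\begin{lem}\label{lem:mean}
$\displaystyle\Phi_{u,v}(Y)=\int e^{2\Lambda(Y)}\,d\mu_{u,v}(\Lambda)$ for all $Y\in\ft_\R$.
\end{lem}

\begin{proof}
Both sides are real analytic on $\ft_\R$; for the right side, see the end of Section~\ref{sec:prelim}. So it suffices to compare Taylor series at $0$. We have $\Psi_{u,v}(e^Yk)=\Psi_{u,v}(\exp\Ad(k^{-1})Y)$. Hence the term of degree $n$ of $M_{u,v}$ is $\langle z_nu,v\rangle$, where
\[
z_n=\frac1{n!}\int_{H_c}(2\Ad(k)Y)^n\,dk\in Z(\fh).
\]
On a finite dimensional irreducible module of infinitesimal character $\Lambda$, the series $\sum z_n$ acts by the normalized character at $e^{2Y}$. By Weyl's formula this is
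\[
\frac{\varpi(\rho)}{\varpi(\Lambda)\,d(Y)}\sum_{w\in W}\epsilon(w)e^{2w\Lambda(Y)}.
\]
By Zariski density, the same expression gives $z_n(\Lambda)$ for every $\Lambda$. Multiplying by $d$ and applying $\varpi(\rho)^{-1}\partial_\varpi$ turns it into $\sum_we^{2w\Lambda(Y)}$, as required.
\end{proof}

\subsection{The filtration and the residue pairing}
Cover $X$ by finitely many charts $N\ni n\mapsto Bnh_0$, with $h_0\in H_c$. On one chart, the sections of $\cO_X\otimes V$ form $\cP=\cO(N)\otimes V$. We let $D\in U(\fg)$ act on $\cP$ by $\Ad((nh_0)^{-1})D$. For $\xi\in\fn^+$, put $\nabla_\xi=\partial_\xi+\xi$, where $\partial_\xi$ differentiates along $\exp(\epsilon\xi)n$. The $\nabla_\xi$ define an action of the ring $\mathcal D(N)$ of differential operators, which commutes with $U(\fg)$. Thus $\cP$ is a cyclic module over
\[
\cA=\mathcal D(N)\otimes U(\fg).
\]
As before, we add $\rho$ to the action of $\ft$. We define $\cP'$ from $V'$ in the same way.

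In this subsection $\eta$ is any dominant cocharacter, possibly singular. It grades $\cA$, with $\mathcal D(N)$ in degree $0$. The diagonal action of $\fh$ is generated over $\cO(N)$ by the $\nabla_\xi$ and by $\ft+\fn^-$. So, for regular $\eta$, the sections of $\cV_k$ on the chart form $\cA_{\le k}u_0$.

For a function $f$ on $[0,\infty)$, write $\hat f(w)=\int_0^\infty f(s)e^{-2ws}ds$. When $\hat f$ continues meromorphically, $\Res_cf$ denotes the sum of its residues on $\Re w=c$. Put $h(n,t)=\eta(t)^{-1}nh_0$. For $a\in\cP$, $b\in\cP'$ and $\phi\in C_c^\infty(N\times\C,\cE)$, let $f_{a,b,\phi}(s)$ be the mean over $|t|=e^{-s}$ of
\[
e^{2s\rho(\eta)}\int_NS(a(n),b(n))\bigl(h(n,t)^{-1}\phi(n,t)\bigr)\,dn .
\]

\begin{prop}\label{prop:filt}
a) $\cP$ has a unique increasing filtration $(F_c)_{c\in\R}$, with jumps in finitely many cosets of $\mathbb Z$, such that:
\begin{itemize}
\item $\cA_jF_c\subset F_{c+j}$;
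\item $\cA_{\le c-k_0}u_0\subset F_c\subset\cA_{\le c+k_0}u_0$ for some $k_0$ and all $c$;
\item $\eta$ has on $\gr_c=F_c/F_{<c}$ a minimal polynomial whose roots have real part $c$.
\end{itemize}
We write $F'_c$ and $\gr_c'$ for the corresponding objects of $\cP'$.

b) $\hat f_{a,b,\phi}$ is meromorphic, and its poles are among these roots. If $a\in F_c$, they satisfy $\Re w\le c$. If also $b\in F_c'$, then $\Res_cf_{a,b,\phi}$ depends only on $\phi|_{t=0}$ and on the classes of $a$ and $b$.

c) Taking $\phi(n,0)=\chi(n)m$, with $\chi\in C_c^\infty(N)$, defines a pairing $\beta_c$ of $\gr_c$ with $\gr'_c$, with values in distributions on $N$. It is $\cO(N)$-sesquilinear, and
\begin{equation}\label{eq:adj}
\beta_{c+j}(\xi a,b)=\beta_c(a,\xi^\dagger b),\qquad \xi\in\fg_j .
\end{equation}
If $a\in\gr_c$ and $\beta_c(a,\gr_c')=0$, then $a=0$.
\end{prop}

\begin{proof}
Uniqueness in a) follows, as usual, because the minimal polynomials at different levels are coprime.

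Suppose that $\lambda$ is regular. The translates of $\cM$ by $h(n,t)$ form a regular holonomic module $\cN$ on $N\times\C^*\times\mathcal Y$. It is perfectly paired with the module $\cN'$ formed from $\cM'$. Its global sections are $\cP[t^{\pm1}]$. On them $\mathcal D(N)$ acts as above, $\xi\in\fg_j$ acts by $t^j\xi$, and $t\partial_t$ acts on $t^k\cP$ by $k+\rho(\eta)-\eta$.

Apply Theorem~\ref{thm:nearby} with $Z=N\times\mathcal Y$. By \cite{BB}, $\Gamma$ is exact, $\Gamma(\cN^\alpha)$ is finitely generated, and $\gr^\alpha\cN'$ is generated by its global sections. Rescaling $t$, combined with the action of $\eta$ on $\mathcal Y$, preserves $\cN$. By uniqueness it preserves the filtration, so $\Gamma(\cN^\alpha)$ is graded by powers of $t$. Put
\[
F_c=\cP\cap\Gamma(\cN^{\alpha}),\qquad\alpha=\rho(\eta)-c .
\]
Then $\Gamma(\cN^\alpha)=\bigoplus_kt^kF_{c+k}$. The submodule generated by $u_0$ over $\mathcal D(N)$, $U(\fg)$, $t$ and $t\partial_t$ is $\bigoplus_kt^k\cA_{\le k}u_0$. Both are finitely generated, and both give $\cP[t^{\pm1}]$ after inverting $t$. So each is contained in a power of $t$ times the other. Now a) and b) follow from Theorem~\ref{thm:nearby}. Identity \eqref{eq:adj} expresses the $G_c$-invariance of $m$.

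Suppose that $\beta_c(a,\gr_c')=0$. Let $\psi$ be the perfect pairing between $\gr^\alpha\cN$ and $\gr^\alpha\cN'$. We claim that $\psi(a,b)$ annihilates $\chi\otimes m$ for every $\chi$ and every global section $b$. For $b\in\gr'_c$ this is the hypothesis. For $b\in t^k\gr'_{c+k}$ with $k\ne0$, the integral over the argument of $t$ vanishes, because $\eta(e^{i\vartheta})$ fixes $m$. This proves the claim. Now replace $b$ by its images under $U(\fg)$. Helgason's theorem on $\mathcal Y$ gives $\psi(a,b)=0$ for all global $b$. These generate $\gr^\alpha\cN'$, so $a=0$.

For general $\lambda$, let $\cP_1$ be attached to $V_1$. The map $a\otimes e\mapsto a(n)\otimes(nh_0)^{-1}e$ identifies $\cP_1\otimes E_1$, as an $\cA$-module, with the module attached to $V_1\otimes E_1$. If $e$ has $\eta$-weight $j$, then $h(n,t)$ carries $(nh_0)^{-1}e$ to $t^{-j}e$. So the tensor product filtration satisfies a) and b). The pairing in c) is the tensor product of the pairing for $V_1$ with the inner product of $E_1$, hence it is nondegenerate. The projection onto $V$ is given by a central element of $U(\fg)$. It preserves the filtration, and its adjoint is the projection onto $V'$. So all assertions pass to $V$.
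\end{proof}

\subsection{Residues of the spherical mean}
If $Bk$ lies in a chart, with $k\in H_c$, we write $k=b(n)nh_0$ with $b(n)\in B$. Then
\begin{equation}\label{eq:chart}
e^Y\eta(t)^{-1}k=e^Y\bigl(\eta(t)^{-1}b(n)\eta(t)\bigr)\,h(n,t).
\end{equation}
The middle factor is polynomial in $t$, because $\eta$ is dominant. Use a partition of unity on $X=T_c\backslash H_c$. It follows that $e^{2s\rho(\eta)}M_{u,v}(Y+s\eta)$, and each of its derivatives in $Y$, is a finite sum of functions $f_{u,v,\phi}(s)$. Proposition~\ref{prop:filt}\,b), Lemma~\ref{lem:mean} and $W$-invariance give the following.

\begin{lem}\label{lem:cauchy}
For each rational $Y\in\ft_\R$ there is a closed discrete set $A_Y\subset\R$ with this property. For all $u\in V$, the function $\int(w-\Lambda(Y))^{-1}d\mu_u(\Lambda)$, defined for $\Re w\gg0$, continues meromorphically, and its poles have real parts in $A_Y$.
\end{lem}

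Now let $\eta$ be regular and generic. By uniqueness, the filtrations $F_c$ glue to a filtration of $\cO_X\otimes V$. We write $u\in F_c$ if the constant section $u$ lies in $F_c$ on every chart, and $[u]$ for its class in $\gr_c$. The set of such $u$ is stable under $U(\fh)$.

Let $u\in F_c$ and $v\in F'_c$. Apply $\Res_c$ to $e^{2s\rho(\eta)}\Psi_{u,v}(e^{s\eta}h)$, integrated against test functions of $h\in H_\C$. This defines a distribution $\mathcal B([u],v)$ on $H_\C$. At $t=0$, the middle factor in \eqref{eq:chart} becomes the component of $b(n)$ in $T$. Hence $\mathcal B([u],v)$ is left invariant under $T_c\exp\fn^-$. On a chart it is given by
\begin{equation}\label{eq:B}
\mathcal B(a,v)(e^Ynh_0)=e^{-2\rho(Y)}\,\beta_c(e^{2Y}a,[v])(n),\qquad a=[u].
\end{equation}
Here $e^{2Y}a$ makes sense because $S(\ft)[u]$ is finite dimensional. To verify \eqref{eq:B}, differentiate in $Y$. This acts on both arguments of the pairing, and the two actions agree because $e^{-Y}m$ is $T_c$-invariant.

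Taking left derivatives along $\ft_\R$, we see that \eqref{eq:B} defines a distribution on $H_\C$ for every $a\in S(\ft)[u]$. Right antiholomorphic derivatives act on $v$. Put
\[
(a,v)=\int_{H_c}\mathcal B(a,v)(k)\,dk .
\]
Since $\eta$ is regular, the terms of $d(Y)$ with $w\neq1$ move all poles strictly to the left. Therefore, for $q\in S(\ft)$,
\begin{equation}\label{eq:res}
\Res_c\bigl(s\mapsto(\partial_q\Phi_{u,v})(s\eta)\bigr)=\varpi(\rho)^{-1}(q\varpi[u],v).
\end{equation}
Moreover, if $u\in F_{<c}$, the Laplace transform of this function has no pole with $\Re w\ge c$, whatever $v$ is.

\section{Completion of the proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Real parts of the spectrum}
We have to exclude contributions of the continuous spectrum to \eqref{eq:res}. The next two lemmas prepare for this.

\begin{lem}\label{lem:finite}
For $u\in V$, the points of $\supp\mu_u$ have only finitely many real parts.
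\end{lem}

\begin{proof}
Let $R$ be the closure of the set of real parts; it is compact. Each $\Lambda$ in the support satisfies $\iota\Lambda=\bar\Lambda$ for some $\iota$ in the finite set $W\iota_0$. This $\iota$ fixes $\Re\Lambda$, and $\Im\Lambda$ is orthogonal to every vector fixed by $\iota$. We use two observations.

$(\alpha)$ Let $Y$ be rational, $c\in\R$ and $u'\in V$. Suppose that $\Lambda(Y)$ is real for all $\Lambda\in\supp\mu_{u'}$ with $\Re\Lambda(Y)>c$. Then these values lie in $A_Y$. This follows from Lemma~\ref{lem:cauchy} by Stieltjes inversion, since the rest of the measure contributes a holomorphic function on $\Re w>c$.

$(\beta)$ Suppose that $R$ has finitely many points $x$ of norm $>r$. Let $z(\Lambda)$ be the product of $\langle w\Lambda,x\rangle-|x|^2$ over these $x$ and all $w\in W$. Then $\supp\mu_{zu}$ is exactly the part of $\supp\mu_u$ where $|\Re\Lambda|\le r$. We say that $zu$ is $u$ \emph{cut at radius $r$}.

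Assume that $R$ is infinite. Let $x_0$ be an accumulation point of $R$ of largest norm $r$. Then $(\beta)$ applies to every radius $>r$. For every neighbourhood $O$ of $x_0$, there is $\delta>0$ such that
\begin{equation}\label{eq:cap}
|Y-x_0|<\delta,\quad|x|\le r+\delta,\quad\langle x-x_0,Y\rangle>-\delta\quad\Longrightarrow\quad x\in O.
\end{equation}
Let $\mathfrak f$ be the common fixed space of those $\iota$ which fix $x_0$. It is a rational subspace containing $x_0$. Take $O$ so small that any $\iota$ fixing a point of $O$ also fixes $x_0$.

Choose a rational basis of $\mathfrak f$ within distance $\delta$ of $x_0$. For each basis vector $Y$, apply $(\alpha)$ to $u$ cut at radius $r+\delta$, with $c=\langle x_0,Y\rangle-\delta$. We get $\langle x,Y\rangle\in A_Y$ for all $x\in R$ near $x_0$. Since $A_Y$ is discrete, we may shrink $O$ and $\delta$ so that
\[
x-x_0\perp\mathfrak f,\qquad|x|^2=r^2+|x-x_0|^2\qquad(x\in R\cap O).
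\]

Choose $x_n\in R\cap O$ with $d_n=|x_n-x_0|>0$, $d_n\to0$, and $(x_n-x_0)/d_n\to e$. Each $x_n$ has norm $>r$, so it is isolated in $R$ and is the real part of a point of the support. Let $\mathfrak f'\supset\mathfrak f$ be the common fixed space of those $\iota$ which fix $x_0$ and $e$. Choose $\kappa\in(0,1)$ such that any $\iota$ fixing some $y\ne0$ with $\langle y,e\rangle\ge(1-\kappa)|y|$ also fixes $e$. Take
\[
Y=Y_0+\tau e',\qquad Y_0\in\mathfrak f,\quad e'\in\mathfrak f',\quad\tau>0,
\]
all rational, with $|e'-e|<\kappa/4$ and $|Y-x_0|<\delta$. Let $u_n$ be $u$ cut at radius $|x_n|$, and put $c_n=\langle x_0,Y\rangle+\tau(1-\kappa/2)d_n$.

Let $n$ be large, and let $\Lambda\in\supp\mu_{u_n}$ satisfy $\Re\Lambda(Y)>c_n$. By \eqref{eq:cap}, $\Re\Lambda\in O$. So $y=\Re\Lambda-x_0$ is orthogonal to $\mathfrak f$, and $|y|\le d_n$. Then $\langle y,e'\rangle>(1-\kappa/2)d_n$, whence $\langle y,e\rangle\ge(1-\kappa)|y|$. The $\iota$ attached to $\Lambda$ fixes $x_0$ and $y$, hence $e$, hence $Y$. Thus $\Lambda(Y)$ is real.

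For large $n$ we have $\langle x_n,Y\rangle>c_n$, so $(\alpha)$ gives $\langle x_n,Y\rangle\in A_Y$. But these numbers tend to $\langle x_0,Y\rangle$ and are strictly larger than it. This contradicts the discreteness of $A_Y$.
\end{proof}

\begin{lem}\label{lem:loc}
Let $\eta$ be regular dominant and $\Re\Lambda$ dominant. Put $c=\Re\Lambda(\eta)$, and let $u\in V$.

a) There is $z\in Z(\fh)$ with $z(\Lambda)\ne0$ and $zu\in F_c$. The same holds in $V'$, with $\bar\Lambda$ in place of $\Lambda$.

b) If $\Lambda$ is Hermitian, we may also arrange that $\Re\Lambda'(\eta)\le c$ for all $\Lambda'\in\supp\mu_{zu}$.
\end{lem}

\begin{proof}
a) Suppose $u\in F_{c'}$ with $c'>c$. Let $p$ be the minimal polynomial of $\eta$ on $\gr_{c'}$. The element $z(\Lambda')=\prod_{w\in W}p((w\Lambda')(\eta))$ of $Z(\fh)$ kills $\gr_{c'}$. It does not vanish at $\Lambda$, because $\Re(w\Lambda)(\eta)\le c$. Finitely many such steps suffice.

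b) By Lemma~\ref{lem:finite}, $\supp\mu_u$ lies in a finite $W$-stable union of sets $x+i\ker(\iota+1)$, where $x\in\ft_\R$, $\iota\in W\iota_0$ and $\iota x=x$. Consider the complex affine spaces $x+\ker(\iota+1)_\C$. Those which miss $W\Lambda$ are killed by some $z\in Z(\fh)$ with $z(\Lambda)\ne0$. If one of them contains $w\Lambda$, then
\[
x=\tfrac12(w\Re\Lambda+\iota w\Re\Lambda).
\]
Since $\Lambda$ is Hermitian, both terms in the bracket lie in $W\Re\Lambda$. Hence $\langle x,\eta\rangle\le c$.
\end{proof}

\subsection{Proof of i)}
Let $C$ be an open cone in the dominant chamber, and $\eta_1\in C$ a cocharacter. By Proposition~\ref{prop:filt}\,a), there is a nonzero polynomial $p_1$ such that, on each chart and for both $V$ and $V'$,
\[
p_1(\eta_1)u_0=\sum_\nu D_\nu u_0 .
\]
The sum is finite, and $D_\nu\in\cA$ has $T$-weight $\nu$ with $\nu(\eta_1)<0$. These weights remain negative on an open subcone $C_1$ containing $\eta_1$. Choose $\eta_2\in C_1$ independent of $\eta_1$, and repeat. We obtain a basis $\eta_1,\dots,\eta_l$ of $\ft$, polynomials $p_i$, and an open cone on which all the weights involved are negative.

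Let $\eta$ be a cocharacter in this cone. Each $p_i(\eta_i)$ kills the class of $u_0$ in the graded module of the filtration $\cA_{\le k}u_0$. That module is spanned by images of this class under $T$-weight vectors of $\cA$. So $\ft$ acts locally finitely on it, and $\eta$ is generic.

For generic $\eta$, the algebra $\ft$ acts locally finitely on $\cP/F_d$ for every $d$. Let $c=\Re\Lambda(\eta)$. If $d<c$, the generalized $\Lambda$-eigenspace of $\cP/F_d$ is identified with $(\gr_c)_\Lambda$. These identifications are compatible with the action of $\fn^-$. By the second property in Proposition~\ref{prop:filt}\,a), for $k\gg0$ we get on each chart
\begin{equation}\label{eq:J}
(Q_k)_\Lambda=(\gr/\fn^-\gr)_\Lambda,\qquad\gr=\textstyle\bigoplus_{c'}\gr_{c'} .
\end{equation}
The right side depends on neither $k$ nor $u_0$. This proves i). For $u\in F_c$, the section $j_\Lambda(u)$ is the image of the $\Lambda$-component $[u]_\Lambda$ of $[u]$.

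\subsection{Proof of ii)}
Keep $c=\Re\Lambda(\eta)$. An element $z\in Z(\fh)$ with $z(\Lambda)\ne0$ acts invertibly on $\cJ_\Lambda$ and on $P_\Lambda V$. By Lemma~\ref{lem:loc}, we may therefore assume that $u\in F_c$ and that $\Re\Lambda'(\eta)\le c$ on $\supp\mu_u$. Put $a=\varpi[u]_\Lambda$.

\emph{Step 1.} We show that there is $C_0>0$ such that, for all $q\in S(\ft)$ and all $v\in V'$ with $v\in F'_c$,
\begin{equation}\label{eq:key}
(qa,v)=C_0\,q(\Lambda)\,\langle P_\Lambda u,v\rangle .
\end{equation}
By Lemma~\ref{lem:mean}, the Laplace transform of $(\partial_q\Phi_{u,v})(s\eta)$ is
\[
\frac12\int\frac{q(\Lambda')}{w-\Lambda'(\eta)}\,d\mu_{u,v}(\Lambda'),\qquad\Re w>c .
\]
Let $\Re w_0=c$. Multiply by $w-w_0$ and let $w\to w_0$ horizontally. By dominated convergence, the pole at $w_0$ is at most simple. Its residue is $\frac12\int q\,d\mu_{u,v}$, taken over the hyperplane $\Lambda'(\eta)=w_0$. Only finitely many $w_0$ on the line can be poles. Let $\Pi$ be the union of the corresponding hyperplanes, together with the one through $\Lambda$. Then \eqref{eq:res} reads
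\begin{equation}\label{eq:moments}
(q\varpi[u],v)=\tfrac12\varpi(\rho)\int_\Pi q\,d\mu_{u,v}.
\end{equation}

The annihilator $I$ of $[u]$ in $Z(\fh)$ has finite codimension. For $z\in I$ we have $zu\in F_{<c}$. So the transform of $\Phi_{zu,zu}(s\eta)$ has no pole on the line, which gives $\int_\Pi|z|^2d\mu_u=0$. Hence the restrictions of $\mu_u$ and $\mu_{u,v}$ to $\Pi$ are carried by the finite zero set of $I$.

Choose $q_0\in S(\ft)$ with $q_0[u]=[u]_\Lambda$ and $q_0(\Lambda)=1$, vanishing at the other points of this finite set. Replacing $q$ by $qq_0$ in \eqref{eq:moments} gives \eqref{eq:key}.

\emph{Step 2.} We show that
\begin{equation}\label{eq:prim}
\beta_c(S(\ft)[u],\fn^-\gr')=0,\qquad\beta_c(\fn^-\gr,[v])=0 .
\end{equation}
Let $\xi\in\fn^+$ be a root vector, of $\eta$-weight $j>0$. The section $u$ is constant, so $\xi u=\nabla_\xi u\in F_c$. Hence $\xi[u]=0$ in $\gr_{c+j}$, and $\xi$ kills $S(\ft)[u]$. The same holds for $v$. Now apply \eqref{eq:adj}.

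\emph{Step 3.} Suppose that $\varpi\cdot j_\Lambda(u)=0$. By \eqref{eq:J}, $S(\ft)a\subset\fn^-\gr$ on each chart. By \eqref{eq:prim} and \eqref{eq:B}, $(a,v)=0$. So \eqref{eq:key} gives $\langle P_\Lambda u,v\rangle=0$ for all $v\in F'_c$. For an arbitrary $v\in V'$, Lemma~\ref{lem:loc}\,a) provides $z$ with $zv\in F'_c$ and $z(\bar\Lambda)\ne0$. We have
\[
\langle P_\Lambda u,zv\rangle=\overline{z(\bar\Lambda)}\,\langle P_\Lambda u,v\rangle .
\]
Therefore $P_\Lambda u=0$.

\emph{Step 4.} Conversely, suppose that $P_\Lambda u=0$. By \eqref{eq:key}, $(qa,v)=0$ for all $q$ and all $v\in F'_c$. We claim that all the distributions $\mathcal B(qa,v)$ vanish.

Suppose not. The maximal ideal of $\Lambda$ in $S(\ft)$ acts nilpotently on $S(\ft)a$. So we can choose $q$ such that the map $v\mapsto\mathcal B(qa,v)$ is nonzero, but becomes zero when $q$ is multiplied by any element of that ideal. By \eqref{eq:B}, each $\mathcal B(qa,v)$ then transforms on the left under $e^Y$ by $e^{2(\Lambda-\rho)(Y)}$. It is thus a distribution vector in a spherical principal series of $H_\C$, whose parameter has dominant real part. Its Poisson transform is
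\[
g\longmapsto\int_{H_c}\mathcal B(qa,v)(kg)\,dk .
\]
The antiholomorphic derivatives of this function at $1$ are the numbers $(qa,Dv)$, with $D\in U(\fh)$. They all vanish. By Helgason's theorem $\mathcal B(qa,v)=0$, a contradiction. The claim follows.

So, on each chart, $a$ is $\beta_c$-orthogonal to $\cO(N)S(\ft)[v]$ for all $v\in F'_c$. By \eqref{eq:prim}, it is orthogonal to $\fn^-\gr'$. By \eqref{eq:adj}, it is orthogonal to every generalized eigenspace of $\gr'_c$ other than that of $\bar\Lambda$.

These three subspaces span $\gr'_c$. Indeed, by \eqref{eq:J} for $V'$, the module $(\gr'/\fn^-\gr')_{\bar\Lambda}$ is a quotient of $\cP'$. It is therefore generated over $\cO(N)$ by the images of the constant sections. By Lemma~\ref{lem:loc}\,a), each of these images is an $S(\ft)$-multiple of the image of some $v\in F'_c$.

Proposition~\ref{prop:filt}\,c) now gives $a=0$, so $\varpi\cdot j_\Lambda(u)=0$. This proves ii).

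\subsection{Proof of iii)}
Let $\Lambda$ be regular. Then $\varpi$ is invertible on $\cJ_\Lambda$, so ii) gives $j_\Lambda(V)\cong P_\Lambda V$. In particular $Z(\fh)$ acts on $j_\Lambda(V)$ by the character $\Lambda$. The sections $j_\Lambda(V)$ generate $\cJ_\Lambda$ over $\cO_X$, and the map $\ft^*\to\ft^*/W$ is \'etale at $\Lambda$. Hence $\ft$ acts on $\cJ_\Lambda$ by $\Lambda$. We obtain a surjection $\Delta_\Lambda(P_\Lambda V)\to\cJ_\Lambda$, which is injective on global sections. By \cite{BB} it is an isomorphism. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Examples}\label{sec:ex}

We give three kinds of examples. The pair $(G,H)$ need not be symmetric, and the restrictions need not be admissible.

\subsection{Cohomological representations}
Let $\xi\in i\,\mathrm{Lie}(L)$. Let $\mathfrak q\subset\fg$ be the sum of the nonnegative eigenspaces of $\operatorname{ad}\xi$, and $\fu$ its nilradical. Let $\lambda$ be the character by which $\mathfrak q$ acts on a $\mathfrak q$-stable line in an irreducible finite dimensional representation of $G_\C$. The case $\lambda=0$ is allowed. The unitary representations $A_{\mathfrak q}(\lambda)$ of $G$ and $A_{\mathfrak q\cap\fh}(\lambda)$ of $H$ are normalized as in \cite{VZ}.

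\begin{thm}\label{thm:coh}
If $\fu\cap\mathfrak p\subset\fh$, then $A_{\mathfrak q\cap\fh}(\lambda)$ occurs discretely in $\res_H(A_{\mathfrak q}(\lambda))$.
\end{thm}

\begin{proof}
Choose $T$ and the positive roots so that $\xi\in\ft_\R$ is dominant. Let $\mathcal Y_\xi$ be the partial flag variety of $G_\C$ whose base point $o$ is fixed by the parabolic subgroup opposite to $\mathfrak q$. Its tangent space at $o$ is $\fu$. Let $O_K$, $O_H$ and $O_L$ be the orbits of $o$ under $K_\C$, $H_\C$ and $L_\C$. All three are closed.

Let $\cM$ be the $\mathcal D$-module direct image of $\cO_{O_K}$, tensored with the line bundle of weight $\lambda$. By the duality theorem of \cite{HMSW}, in its form for partial flag varieties (see \cite{Os}), $V=A_{\mathfrak q}(\lambda)$ is $\Gamma(\mathcal Y_\xi,\cM)$. Likewise $\sigma=A_{\mathfrak q\cap\fh}(\lambda)$ is the space of sections of the module $\cM_H$ attached to $O_L\subset O_H$. Its infinitesimal character $\Lambda=\lambda|_\ft+\rho$ is regular, dominant and Hermitian. The sheaf $\Delta_\Lambda(\sigma)$ is the pullback of $\cM_H$ under $X\to O_H$.

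The hypothesis says that $(\fu\cap\mathfrak k)+(\fu\cap\fh)=\fu$. So $O_K$ and $O_H$ meet transversally along $O_L$, which is a connected component of their intersection. Hence $\cM_H$ is a direct summand of the restriction of $\cM$ to $O_H$, and restriction of sections defines $\ell:V\to\sigma$. The lowest $K$-type consists of the sections of a globally generated line bundle on $O_K$. Therefore $\ell\ne0$.

Choose a generic $\eta$ so close to the ray of $\xi$ that it is positive on all $T$-weights of $\fu$. Then $\fg_{<0}$ lies in the stabilizer of $o$, and is killed by the twisting character. Hence $\tilde\ell$ kills $\fu^-(\cO_X\otimes V)$. Remark~\ref{rmk:jets} and Corollary~\ref{cor:sbo} finish the proof.
\end{proof}

Statements of this kind, for particular groups or under further hypotheses, are the local input to the Lefschetz theorems of Harris and Li \cite{HL} and of Bergeron \cite{Be}. Here the parameter need not be far from the walls, and neither representation need be tempered.

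\subsection{Split subgroups and Casselman's Jacquet module}
Assume that $H$ is split, and take $\ft_\R\subset\mathfrak p$. The base point $x\in X$ then lies in the open $L_\C$-orbit, and its stabilizer is the finite abelian group $M_0=L_\C\cap T$. Let $\Lambda$ be regular and Hermitian, with $\Re\Lambda$ dominant, and let $\varepsilon$ be a character of $M_0$. Let $\sigma(\varepsilon,\Lambda)$ be the irreducible module whose localization $\Delta_\Lambda$ has fibre $\varepsilon$ at $x$. When $\Re\Lambda$ is strictly dominant, this is the Langlands quotient of the minimal principal series with parameters $(\varepsilon,\Lambda)$. Take any dominant cocharacter $\eta$ on which no nonzero $T$-weight of $\fg$ vanishes.

\begin{prop}\label{prop:split}
For $r\gg0$, the multiplicity of $\sigma(\varepsilon,\Lambda)$ in $\res_H(\pi)$ is the dimension of the generalized $(\varepsilon,\Lambda-\rho)$-eigenspace of $M_0\times\ft$ in
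\[
V\big/\bigl(\fn^-V+(\fg_{<0})^rV\bigr).
\]
Here the action of $\ft$ is not shifted. In particular, $\sigma(\varepsilon,\Lambda)$ is unitary if this eigenspace is nonzero.
\end{prop}

\begin{proof}
We may move $\eta$ to a generic cocharacter without changing $\fg_{<0}$. Since $\fh=\ft+\fn^-+\mathfrak l$, the fibre of $Q_k$ at $x$ is the quotient of $V$ by $\fn^-V+U(\fg)_{\le-k}U(\mathfrak l)u_0$. Since $\fg=\fg_{\le0}+\mathfrak k$, we have $V=U(\fg_{\le0})U(\mathfrak k)u_0$, and $U(\mathfrak k)u_0$ is finite dimensional. So the two decreasing families $U(\fg)_{\le-k}U(\mathfrak l)u_0$ and $(\fg_{<0})^rV$ are cofinal. Thus the eigenspace in the statement is the $\varepsilon$-component of the fibre of $\cJ_\Lambda$ at $x$.

By Theorem~\ref{thm:main}\,iii), $\cJ_\Lambda$ is the direct sum of the localizations of the discrete components. Among these, exactly the copies of $\sigma(\varepsilon,\Lambda)$ contribute $\varepsilon$ to the fibre at $x$, and each contributes it once.
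\end{proof}

For instance, let $\pi$ be the tensor product of two complementary series of $SL(2,\R)$, with parameters $0<\nu_1,\nu_2<\frac12$ in the normalization $\rho=\frac12$. The candidates for $\Lambda$ are $\pm\nu_1\pm\nu_2-\frac12-n$, with $n\ge0$. Only $\nu_1+\nu_2-\frac12$ can be positive. We recover the complementary series component found by Puk\'anszky; see \cite{Re}.

\subsection{Discrete Series of the subgroup}
Let $\sigma$ be a Discrete Series of $H$. We may take $T\subset L_\C$, with the base point $x$ in the closed orbit that supports $\Delta_\Lambda(\sigma)$. This sheaf is filtered by the order of transversal derivatives. The $T$-weights at $x$ of the graded pieces are a fixed weight plus sums of positive roots. So their values on $\eta$ are bounded below.

On the other hand, the weights at $x$ of $\cU_{-k}\otimes U(\mathfrak l)u_0$ have values at most $-k+k_0$ on $\eta$, for a constant $k_0$. Suppose that $\tilde\ell$ were nonzero on a homogeneous subbundle of finite rank of this bundle. Its top transversal symbol would be a nonzero $L_\C$-equivariant map of bundles on the closed orbit. This is impossible for large $k$.

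Thus every $\ell\in\Hom_{\fh,L}(V,\sigma)$ satisfies Corollary~\ref{cor:sbo}\,b). For Discrete Series of $H$, then, algebraic and unitary multiplicities agree, whatever $\pi$ is. This is the property that makes the algebraic computations of \cite{GW,OV} sufficient, and it does not require admissibility.

\section{Partial list of symbols and definitions}

\noindent
- $V$, $V'$, $P_\Lambda$, $\mu_{u,v}$, $\varpi$, Hermitian parameter: Section~\ref{sec:prelim}.\\
- $X$, $\Delta_\Lambda$, $\cU_k$, $Q_k$, $\cJ_\Lambda$, $j_\Lambda$, generic cocharacter: Section~\ref{sec:main}.\\
- $\Psi_{u,v}$, $M_{u,v}$, $\Phi_{u,v}$, $\partial_q$: Subsection~\ref{sub:coef}.\\
- $\cP$, $\cA$, $F_c$, $\gr_c$, $\beta_c$, $\Res_c$: Proposition~\ref{prop:filt} and the lines before it.\\
- $\mathcal B(a,v)$, $(a,v)$: formula \eqref{eq:B} and the lines after it.

\end{document}
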